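\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ma}{\mathbf}
\newcommand{\x}{\ma{x}}
\newcommand{\y}{\ma{y}}
\newcommand{\z}{\ma{z}}
\newcommand{\w}{\ma{w}}
\newcommand{\uu}{\ma{u}}
\newcommand{\vv}{\ma{v}}
\newcommand{\e}{\ma{e}}
\newcommand{\al}{\boldsymbol{\alpha}}
\newcommand{\be}{\boldsymbol{\beta}}
\newcommand{\ga}{\boldsymbol{\gamma}}
\newcommand{\la}{\boldsymbol{\lambda}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{pro}{Proposition}
\theoremstyle{definition}
\newtheorem*{notat}{Notation}

\begin{document}

\title{A cubic analogue of Siegel's lemma}
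\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every cubic form $C\in\Z[X_1,\ldots,X_n]$ with $n>108^2$ is shown to have a
non-trivial integer zero of size $O_n(\|C\|^{36/(\sqrt n-108)})$. The result
extends to systems. It implies that any $R$ real cubic forms in more than
$(216R)^2$ variables simultaneously take arbitrarily small values at
non-zero integer points.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F\in\Z[X_1,\ldots,X_n]$ be a non-zero form, and write $\|F\|$ for the
largest modulus of its coefficients. If $F$ has a zero
$\x\in\Z^n\setminus\{\ma 0\}$, let $\Lambda_n(F)$ be the least value of
$|\x|=\max_i|x_i|$ among such zeros. Our concern is with how small
$\Lambda_n(F)$ must be when $n$ is large.

For linear forms, Siegel's lemma gives
$\Lambda_n(F)\ll_n\|F\|^{1/(n-1)}$, so that additional variables force
smaller zeros. For quadratic forms they need not do so, since the exponent
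$(n-1)/2$ found by Cassels \cite{cassels} is best possible.

A cubic form $C$ always has a non-trivial zero when $n\ge10$, by the recent
theorem of Bonolis, Browning, Glas and Wang \cite{bbgw}. Browning, Dietmann
and Elliott \cite{bde} gave the bound $\Lambda_n(C)\ll\|C\|^{360000}$ for
$n\ge17$. Bernert \cite{bernert} corrected and refined their work, reaching
the exponent $132484$ for $n\ge14$. For very large $n$, Pitman \cite{pitman}
had earlier obtained any exponent exceeding $25/6$. Schmidt
\cite[Theorem 2]{schmidt} went on to show that cubic forms resemble linear
forms rather than quadratic ones, in that
$$
\Lambda_n(C)\ll_n\|C\|^{e(n)}
$$
for a function $e(n)$ tending to $0$. His proof is an elaborate induction
through diagonal forms, and it comes with no explicit rate of decay. We will
show that one may take $e(n)\ll n^{-1/2}$, with no hypothesis on $C$.

\begin{thm}\label{t:least}
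Let $C_1,\ldots,C_R\in\Z[X_1,\ldots,X_n]$ be non-zero cubic forms, with
$n>(108R)^2$. Then they have a common zero $\x\in\Z^n$ such that
$$
0<|\x|\ll_n\big(\|C_1\|\cdots\|C_R\|\big)^{\frac{36}{\sqrt n-108R}}.
$$
In particular $\Lambda_n(C)\ll_n\|C\|^{36/(\sqrt n-108)}$ for every cubic
form $C$ in $n>108^2$ variables.
\end{thm}

Thus $O(\varepsilon^{-2})$ variables suffice for a zero of size
$O_\varepsilon(\|C\|^\varepsilon)$. The same number therefore suffices for a
non-zero solution of size $O_\varepsilon(q^\varepsilon)$ to any homogeneous
cubic congruence modulo $q$. We deduce Theorem~\ref{t:least} from a lower
bound for the number of zeros, which is uniform in the coefficients and
remains valid in boxes far smaller than they are.

\begin{thm}\label{t:count}
Let $C_1,\ldots,C_R\in\Z[X_1,\ldots,X_n]$ be non-zero cubic forms and let
$P\ge2$. Define $E$ by
$$
P^E=\prod_{j=1}^R\big(P^3\|C_j\|\big),
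$$
and suppose that $n\ge(36E)^2$. Then the number $N(P)$ of common zeros
$\x\in\Z^n$ with $|\x|\le P$ satisfies
$N(P)\gg_nP^{\,n-1250E^2}$.
\end{thm}

Much of the interest in $\Lambda_n(C)$ comes from Diophantine inequalities.
Schmidt \cite{schmidt} proved that $R$ real cubic forms in sufficiently many
variables are simultaneously small at some non-zero integer point. Freeman
showed that $359551882$ variables are enough when $R=1$ \cite{freeman1}, and
that $(10R)^{(10R)^5}$ are enough in general \cite{freeman2}. The next result
replaces the latter number by a quadratic function of $R$.

\begin{thm}\label{t:ineq}
Let $C_1,\ldots,C_R\in\R[X_1,\ldots,X_n]$ be cubic forms, with
$n>(216R)^2$. Then for every $P\ge P_0(n)$ there exists $\x\in\Z^n$ such that
$0<|\x|\le P$ and
$$
|C_j(\x)|\le n^3\|C_j\|\,P^{\,6-\frac{\sqrt n}{36R}},\quad(1\le j\le R).
$$
\end{thm}

We have not determined the true order of $e(n)$. If $p$ is prime then the
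first non-zero coordinate of any zero of $\sum_ip^{i-1}X_i^3$ is divisible by
$p$, and so $e(n)\ge1/(n-1)$. However, the square root in
Theorem~\ref{t:least} matches what is known about the mere existence of zeros
of systems. To see this, suppose that $3(R-1)e(n)<1$, and let $M$ be a large
integer. The least zero of
\begin{equation}\label{digits}
C_1+MC_2+\cdots+M^{R-1}C_R
\end{equation}
then has $|C_j(\x)|<M$ for each $j$, so it is a common zero of
$C_1,\ldots,C_R$. Hence a bound $e(n)=o(n^{-1/2})$ would show that $o(R^2)$
variables suffice for $R$ rational cubic forms to have a non-trivial zero.
The best bound in the literature is $n>30R^2$, due to Dietmann and Wooley
\cite{dw}. Our results reach the same order in $R$, with a larger constant,
while controlling the size of the zero and allowing real coefficients.

The example \eqref{digits} also shows the main difficulty. In a box much
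smaller than $\|C\|$, a single form can conceal an arbitrary system, of which
the geometry of the hypersurface $C=0$ gives no sign. We therefore apply the
circle method to an auxiliary system, which is chosen to maximise a certain
ratio. An exponential sum that is too large will lead to a better choice. The
step from one to the other is provided by the following inverse theorem.

\begin{thm}\label{t:inv}
Let $L\ge2$ and $1\le a_1,\ldots,a_m\le L$. Put $|\x|_*=\max_i|x_i|/a_i$ and
$\A=\{\x\in\Z^m:|\x|_*\le1\}$. Let $\Theta$ be a real symmetric trilinear
form on $\R^m$, and let $\delta$ be the proportion of pairs
$(\x,\y)\in\A^2$ for which
$$
\|\Theta(\x,\y,\e_i)\|\le\frac{1}{L^3a_i},\quad(1\le i\le m).
$$
Then there exist $s\ge0$, linearly independent vectors
$\vv_1,\ldots,\vv_s\in\Z^m$ and numbers $b_1,\ldots,b_s\ge1$ such that
$$
|\vv_i|_*\le\frac1{b_i},\qquad
\|\Theta(\vv_i,\vv_j,\vv_l)\|\le\frac{1}{L^3b_ib_jb_l}
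$$
for all $i,j,l$, and
$b_1\cdots b_s\gg_m\delta^7a_1\cdots a_m$.
\end{thm}

What matters here is that the exponent $7$ does not depend on $m$. The
familiar inverse theorems for Weyl sums in several variables, such as those of
Green and Tao \cite{gt}, lose a power of $\delta$ that grows with the
dimension, and this would defeat our argument. Theorem~\ref{t:inv} is an
analogue over $\Z$ of the linear bound for slice rank in terms of analytic
rank over finite fields, due to Adiprasito, Kazhdan and Ziegler \cite{akz} and
to Cohen and Moshkovitz \cite{cm}. Its proof begins as in Lampert's treatment
\cite{lampert} of that bound. After this, a counting argument has to take the
place of linear algebra.

\begin{notat}
Implied constants may depend on $n$, or on the relevant dimension in
statements that do not involve $n$. They depend on nothing else unless this is
indicated, and they are effective. For real $\theta$ we write $\|\theta\|$
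for the distance to the nearest integer and $e(\theta)=e^{2\pi i\theta}$. The
standard basis vectors are $\e_1,\e_2,\ldots$. If $\ma F$ is a trilinear map
then $\ma F(\x)$ stands for $\ma F(\x,\x,\x)$. Empty products equal $1$.
\end{notat}

\section{Skeleton of the proof}

Let $C_1,\ldots,C_R$, $P$ and $E$ be as in Theorem~\ref{t:count}, and set
$$
L=P^{1/2},\qquad K=620E.
$$
Then $3\le E\le\sqrt n/36$ and $K\le n$. Since $N(P)\ge1$, we may assume
throughout that $L$ is large in terms of $n$.

By a \emph{model} we mean a collection of linearly independent vectors
$\w_1,\ldots,\w_m\in\Z^n$, a symmetric trilinear map
$\ma F=(F_1,\ldots,F_r):(\Z^m)^3\to\Z^r$, and real numbers
$a_1,\ldots,a_m,t_1,\ldots,t_r\ge1$, with the following properties.
\begin{enumerate}
\item[(i)] $a_1|\w_1|+\cdots+a_m|\w_m|\le L$.
\item[(ii)] $|F_l(\e_i,\e_j,\e_k)|\le t_l/(a_ia_ja_k)$ for all $i,j,k,l$.
\item[(iii)] If $\x\in\Z^m$ and $\ma F(\x)=\ma0$, then $\sum_ix_i\w_i$ is a
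common zero of $C_1,\ldots,C_R$.
\end{enumerate}
Here $m,r\ge0$ are arbitrary. In particular $r$ may exceed $R$, as
\eqref{digits} suggests that it should. The \emph{merit} of the model is
$$
W=a_1\cdots a_m\prod_{l=1}^r(L^2t_l)^{-K}.
$$
By (i) we have $a_i\le L$, so that $W\le L^n$.

One model is obtained by taking $m=n$, $r=R$, $\w_i=\e_i$, $a_i=L/n$,
$F_l(\x)=6C_l(\x)$ and $t_l=L^3\|C_l\|$. Its merit is
$n^{-n}L^{n-K(2E-R)}\ge2L^{n-2KE}$. We now fix, once and for all, a model
whose merit $W$ is at least half the supremum over all models. Then
$W\ge L^{n-2KE}$, whence
\begin{equation}\label{sizes}
a_1\cdots a_m\ge L^{n-2KE},\qquad\prod_{l=1}^r(L^2t_l)\le L^{2E}.
\end{equation}
It follows that $r\le E$ and $m\ge n-2KE>3r$. Let us put
$$
P_i=La_i,\quad T_l=L^3t_l,\quad V=P_1\cdots P_m,\quad T=T_1\cdots T_r.
$$
Then \eqref{sizes} yields
\begin{equation}\label{VT}
V\ge(a_1\cdots a_m)^2\ge P^{\,n-2KE},\qquad T\le L^{3E}.
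\end{equation}
With $|\x|_*=\max_i|x_i|/a_i$, property (ii) gives
\begin{equation}\label{Fbound}
|F_l(\x,\y,\z)|\le n^3t_l|\x|_*|\y|_*|\z|_*.
\end{equation}

This choice of model is a global counterpart of the $p$-adic minimisation
used by Koll\'ar \cite{kollar} and by Dietmann and Wooley \cite{dw}. We
exploit it only through the following inequality, which is proved in
\S\ref{s:elem}.

\begin{pro}\label{p:comp}
Let $\vv_1,\ldots,\vv_s\in\Z^m$ be linearly independent, and let
$b_1,\ldots,b_s>0$ satisfy $|\vv_i|_*\le1/b_i$. Let $\Gamma$ be a lattice of
rank $\rho\le n$, with successive minima $\mu_1,\ldots,\mu_\rho$ for a norm
$\psi$. Let $\ma G:(\Z^s)^3\to\Gamma$ be a symmetric trilinear map such that
$$
\psi\big(\ma G(\e_i,\e_j,\e_k)\big)\le\frac{n^3}{b_ib_jb_k},
$$
and such that $\ma F(\sum_iy_i\vv_i)=\ma0$ whenever $\ma G(\y)=\ma0$. Then
$$
b_1\cdots b_s\prod_{l=1}^\rho\max\{1,L^2/\mu_l\}^{-K}\ll W.
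$$
\end{pro}

Fix a smooth function $\omega:\R^m\to[0,1]$ which is supported on $[-1,1]^m$
and equals $1$ on $[-\frac12,\frac12]^m$. For $\al\in\R^r$ let
$$
S(\al)=\sum_{\x\in\Z^m}\omega\Big(\frac{x_1}{P_1},\ldots,\frac{x_m}{P_m}\Big)
e\big(\al.\ma F(\x)\big).
$$
Properties (i) and (iii) show that
\begin{equation}\label{NP}
N(P)\ge\int_{[0,1]^r}S(\al)\dd\al.
\end{equation}
If $r=0$ they show at once that $N(P)\gg V$, and so we suppose from now on
that $r\ge1$. Define the height
$$
h(\al)=\min_{q\ge1,\ \uu\in\Z^r}\ \max\big\{q,\ T_1|q\alpha_1-u_1|,\ldots,
T_r|q\alpha_r-u_r|\big\},
$$
where $q$ runs over the positive integers. In \S\ref{s:minor} we combine
Theorem~\ref{t:inv} with Proposition~\ref{p:comp} to obtain the following
estimate.

\begin{pro}\label{p:minor}
For all $\al\in\R^r$ we have $S(\al)\ll V\min\{h(\al),L\}^{-20E}$.
\end{pro}

This says nothing about complete sums to very large moduli, and so we work
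with a truncated singular series. Let $Q=L^{1/3}$ and
$$
S_{\uu,q}=q^{-m}\sum_{\x\bmod q}e\Big(\frac{\uu.\ma F(\x)}q\Big),\quad
A(q)=\sum_{\substack{\uu\bmod q\\ \gcd(\uu,q)=1}}S_{\uu,q},\quad
\mathfrak S(Q)=\sum_{q\le Q}A(q).
$$
The next two results are proved in \S\ref{s:major} and \S\ref{s:ss}.

\begin{pro}\label{p:major}
We have $A(q)\ll q^{-3}$ for $q\le Q$. Moreover, there is a real number
$\mathfrak I\gg1$ such that
$$
\int_{[0,1]^r}S(\al)\dd\al
=\frac VT\big(\mathfrak S(Q)\mathfrak I+O(L^{-1})\big).
$$
\end{pro}

\begin{pro}\label{p:ss}
We have $\mathfrak S(Q)\gg1$.
\end{pro}

The first three theorems now follow quickly. From \eqref{VT}, \eqref{NP} and
Propositions \ref{p:major} and \ref{p:ss} we obtain
$$
N(P)\gg V/T\ge P^{\,n-1240E^2-3E/2}\ge P^{\,n-1250E^2},
$$
which is Theorem~\ref{t:count}. Since $E^2\le n/1296$, this gives
$N(P)\gg P^{n/30}$. There is therefore a constant $P_0(n)\ge2$ such that a
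common zero with $0<|\x|\le P$ exists whenever
\begin{equation}\label{crit}
P\ge P_0(n),\qquad E\le\sqrt n/36.
\end{equation}

For Theorem~\ref{t:least} put $H=\prod_j\|C_j\|$ and
$P=P_0(n)H^{36/(\sqrt n-108R)}$. Then $E=3R+\log H/\log P\le\sqrt n/36$, and
\eqref{crit} holds.

For Theorem~\ref{t:ineq} we may assume that $\|C_j\|=1$ for each $j$. Put
$M=P^{\sqrt n/(36R)-3}$, and obtain $C_j'$ from $MC_j$ by rounding each
coefficient towards zero. Then $1\le\|C_j'\|\le M$, so \eqref{crit} holds for
$C_1',\ldots,C_R'$. At a common zero of these forms with $0<|\x|\le P$ we have
$M|C_j(\x)|\le n^3P^3$, as required.

\section{Elementary preliminaries}\label{s:elem}

We begin with standard facts from the geometry of numbers, for which see
\cite[Chapter VIII]{geom}.

\begin{lemma}\label{l:geom}
Let $\Gamma$ be a lattice of rank $\rho$, with successive minima
$\mu_1\le\cdots\le\mu_\rho$ for a norm $\psi$ on its real span. The following
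hold, with constants depending only on $\rho$.
\begin{enumerate}
\item[(a)] There is a basis $\ma g_1,\ldots,\ma g_\rho$ of $\Gamma$ with
$\psi(\sum_lu_l\ma g_l)\asymp\max_l\mu_l|u_l|$. Hence the number of
$\ma g\in\Gamma$ with $\psi(\ma g)\le X$ is
$\asymp\prod_l\max\{1,X/\mu_l\}$.
\item[(b)] $\mu_1\cdots\mu_\rho\asymp
\det\Gamma/\operatorname{vol}\{\psi\le1\}$.
\item[(c)] The successive minima $\mu_l^*$ of the dual lattice, for the dual
norm, satisfy $\mu_l^*\mu_{\rho+1-l}\asymp1$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p:comp}]
Write $\ma G=\sum_lG_l\ma g_l$ in the basis of Lemma~\ref{l:geom}(a). The
$G_l$ are integral, and $G_l(\e_i,\e_j,\e_k)\ll(\mu_lb_ib_jb_k)^{-1}$. Let
$\w_i'$ be the image of $\vv_i$ under $\x\mapsto\sum_jx_j\w_j$, so that
$|\w_i'|\le L|\vv_i|_*\le L/b_i$. Put $a_i'=cb_i$ and $t_l'=1/\mu_l$. If $c>0$
is small enough in terms of $n$, these data satisfy (i), (ii) and (iii).

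Now delete every index $i$ with $a_i'<1$, setting the corresponding variable
equal to zero. This does not decrease $\prod a_i'$. If $t_l'<1$ then by (ii)
the remaining coefficients of $G_l$ are integers of modulus less than $1$.
Thus $G_l$ vanishes and may be deleted too. What is left is a model, with
merit $\gg b_1\cdots b_s\prod_{\mu_l\le1}(L^2/\mu_l)^{-K}$. This merit is at
most $2W$.
\end{proof}

Next we need Davenport's shrinking lemma \cite[Lemma 12.6]{dav} for boxes
with unequal sides.

\begin{lemma}\label{l:shrink}
Let $(\theta_{ij})$ be a real symmetric $m\times m$ matrix. For $X,Y>0$ let
$M(X,Y)$ be the number of $(\y,\uu)\in\Z^{2m}$ such that
$$
|y_i|\le Xa_i,\qquad\Big|u_i-\sum_j\theta_{ij}y_j\Big|\le\frac Y{a_i},
\quad(1\le i\le m).
$$
If $XY\le1$ and $Z\ge1$ then $M(X,Y)\ll Z^mM(X/Z,Y/Z)$.
\end{lemma}

\begin{proof}
The inequalities define the unit ball of a norm $\psi$ on $\R^{2m}$. By the
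symmetry of the matrix, the integer $\y.\uu'-\y'.\uu$ has modulus at most
$2m\,\psi(\y,\uu)\psi(\y',\uu')$. The integer vectors with $\psi<(2m)^{-1/2}$
therefore span an isotropic subspace for a non-degenerate alternating form.
This has dimension at most $m$, and so $\mu_{m+1}\gg1$. Now apply
Lemma~\ref{l:geom}(a).
\end{proof}

Our last preliminary is a form of a well-known lemma of Vinogradov (compare
\cite[Lemma 3.2]{gt}).

\begin{lemma}\label{l:vino}
Let $\theta\in\R$, $X\ge1$ and $0<\varepsilon<\sigma/12$. Suppose that
$\|t\theta\|\le\varepsilon$ for at least $\sigma X$ integers $t\in[1,X]$. Then
there is a positive integer $q\le1/\sigma$ with
$\|q\theta\|\le\varepsilon/(\sigma X)$.
\end{lemma}

\begin{proof}
Consider the points $(t,u)\in\Z^2$ with $|t|\le X$ and
$|t\theta-u|\le\varepsilon$. If they were not collinear, their convex hull
would have area $\Delta$ with $2\le\Delta\le4\varepsilon X$. By Pick's theorem
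they would then number at most $2\Delta+2\le12\varepsilon X<\sigma X$. So they
are all multiples of one primitive vector $(q,u_0)$ with $q\ge1$. One of the
multipliers is at least $\sigma X$, and the lemma follows.
\end{proof}

\section{The minor arcs}\label{s:minor}

In this section we deduce Proposition~\ref{p:minor} from
Theorem~\ref{t:inv}, whose proof is deferred to \S\ref{s:inv}. Put $\be=6\al$
and $\Theta=\be.\ma F$, and let $\A$ and $\delta$ be as in
Theorem~\ref{t:inv}.

\begin{lemma}\label{l:weyl}
We have $|S(\al)|^4\ll\delta V^4$.
\end{lemma}

\begin{proof}
Two steps of Weyl differencing give
$$
|S(\al)|^4\ll V\sum_{|\x|_*,|\y|_*\le2L}\Big|\sum_{\z\in\Z^m}
\omega_{\x,\y}\Big(\frac{z_1}{P_1},\ldots,\frac{z_m}{P_m}\Big)
e\big(\Theta(\x,\y,\z)\big)\Big|,
$$
where $\omega_{\x,\y}$ is a product of four translates of $\omega$. Let
$\vartheta_i\in[-\frac12,\frac12)$ be congruent to $\Theta(\x,\y,\e_i)$ modulo
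$1$. By partial summation the inner sum is
$O(V\prod_i(1+P_i|\vartheta_i|)^{-2})$.

Fix $\x$, and sort the $\y$ according to the integer parts of the numbers
$y_i/P_i$ and $P_i\vartheta_i$. On taking differences we see that each class
has at most $M(L,L^{-1})$ members, in the notation of Lemma~\ref{l:shrink}
with $\theta_{ij}=\Theta(\x,\e_i,\e_j)$. The sum over $\y$ is therefore
$$
\ll VM(L,L^{-1})\ll VL^mM(1,L^{-2}).
$$
Hence $|S(\al)|^4$ is $O(V^2L^m)$ times the number of pairs with
$|\x|_*\le2L$, $|\y|_*\le1$ and $\|\Theta(\x,\y,\e_i)\|\le L^{-2}/a_i$ for all
$i$. We now fix $\y$ and apply Lemma~\ref{l:shrink} to $\x$, with $X=Z=2L$ and
$Y=L^{-2}$. This yields $|S(\al)|^4\ll V^2L^{2m}\delta(\#\A)^2\ll\delta V^4$.
\end{proof}

Let $\vv_i$ and $b_i$ be supplied by Theorem~\ref{t:inv}. Let $U$ be the
symmetric trilinear form on $\Z^s$ for which $U(\e_i,\e_j,\e_k)$ is the
integer nearest to $\Theta(\vv_i,\vv_j,\vv_k)$. The idea is to adjoin $U$ to
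our system as an extra equation. Thus we take $\Gamma=\Z^r\times\Z$, with
$$
\ma G(\e_i,\e_j,\e_k)=\big(\ma F(\vv_i,\vv_j,\vv_k),\,U(\e_i,\e_j,\e_k)\big)
$$
and
$$
\psi(\ma g,g_0)=\max\big\{|g_1|/t_1,\ldots,|g_r|/t_r,\ L^3|\be.\ma g-g_0|\big\}.
$$
The hypotheses of Proposition~\ref{p:comp} hold, by \eqref{Fbound} and
Theorem~\ref{t:inv}. It remains to estimate the successive minima
$\mu_1,\ldots,\mu_{r+1}$ of $\Gamma$.

\begin{lemma}\label{l:gain}
We have
$$
\prod_{l=1}^{r+1}\max\{1,L^2/\mu_l\}\ll
\frac{1}{\min\{h(\al),L\}}\prod_{l=1}^r(L^2t_l).
$$
\end{lemma}

\begin{proof}
The dual norm of the functional $(\ma g,g_0)\mapsto qg_0-\uu.\ma g$ is
$L^{-3}|q|+\sum_lt_l|q\beta_l-u_l|$. This has order $L^{-3}\psi'(\uu,q)$,
where
$$
\psi'(\uu,q)=\max\big\{|q|,\ T_1|q\beta_1-u_1|,\ldots,T_r|q\beta_r-u_r|\big\}.
$$
Let $h_1\le\cdots\le h_{r+1}$ be the successive minima of $\Z^{r+1}$ for
$\psi'$. Parts (b) and (c) of Lemma~\ref{l:geom} give
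$$
\frac{L^2}{\mu_{r+2-l}}\asymp\frac{h_l}L,\qquad
\prod_{l=1}^{r+1}\frac{h_l}L\asymp\frac1L\prod_{l=1}^r(L^2t_l).
$$
A non-zero integer vector with $q=0$ has $\psi'\ge L^3$. Since
$h(\al)\le6h(\be)$, it follows that $h_1\gg\min\{h(\al),L\}$.

We claim that $h_2\ge L$. Otherwise there are independent vectors $(\uu,q)$
and $(\uu',q')$ with $\psi'<L$, and necessarily $qq'\ne0$. For some $l$ we
then have $1\le|q'u_l-qu_l'|\le2L^2/T_l\le2/L$, which is false. The product
in the lemma therefore has order $\max\{1,L/h_1\}\prod_l(h_l/L)$, and the
result follows.
\end{proof}

Proposition~\ref{p:comp} now shows that
$$
\delta^7a_1\cdots a_m\min\{h(\al),L\}^K\prod_{l=1}^r(L^2t_l)^{-K}\ll W,
$$
or in other words $\delta^7\ll\min\{h(\al),L\}^{-K}$. Since $K/28\ge20E$,
Proposition~\ref{p:minor} follows from Lemma~\ref{l:weyl}.

\section{The major arcs}\label{s:major}

We turn to Proposition~\ref{p:major}. The major arcs consist of the points
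\begin{equation}\label{arc}
\al=\frac{\uu}q+\Big(\frac{\gamma_1}{T_1},\ldots,\frac{\gamma_r}{T_r}\Big),
\qquad q\le Q,\quad\gcd(\uu,q)=1,\quad|\ga|\le Q,
\end{equation}
taken modulo $\Z^r$. Since $T_l\ge L^3=Q^9$, the arcs around distinct
fractions are disjoint. Off the major arcs we have $h(\al)>Q$, and so
Proposition~\ref{p:minor} and \eqref{VT} give
$S(\al)\ll VL^{-6E}\le V/(TL)$ there.

Put $f_l(\bxi)=T_l^{-1}F_l(P_1\xi_1,\ldots,P_m\xi_m)$. By (ii), these cubic
forms have coefficients $O(1)$. Let
$$
I(\ga)=\int_{\R^m}\omega(\bxi)e\big(\ga.\ma f(\bxi)\big)\dd\bxi.
$$
For $\al$ as in \eqref{arc}, we split $S(\al)$ into residue classes modulo $q$
and apply Poisson summation. The zero frequency contributes
$VS_{\uu,q}I(\ga)$. After $J$ integrations by parts, a frequency
$\ma k\ne\ma0$ contributes $O_J(V(qQ/L|\ma k|)^J)$. As $qQ/L\le L^{-1/3}$, the
choice $J=3n$ yields
\begin{equation}\label{pois}
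S(\al)=V\big(S_{\uu,q}I(\ga)+O(L^{-n})\big).
\end{equation}
The major arcs have measure $O(Q^{2r+1}/T)$. Integrating \eqref{pois}, we
therefore obtain the formula in Proposition~\ref{p:major}, with
$\mathfrak I=\int_{|\ga|\le Q}I(\ga)\dd\ga$.

Next we observe that $\min\{h(\al),L\}\ge q\max\{1,|\ga|\}$ in \eqref{arc}.
Indeed, consider a pair $(q',\uu')$ in the definition of $h(\al)$, with
$q'\le L$. If $\uu'/q'\ne\uu/q$ then for some $l$ we have
$T_l|q'\alpha_l-u_l'|\ge T_l/q-LQ>L$. If $\uu'/q'=\uu/q$ then $q\mid q'$, and
the pair gives the value $q'\max\{1,|\ga|\}$. We now compare \eqref{pois} with
Proposition~\ref{p:minor}, first for $\ga=\ma0$ and then for $q=1$. Since
$I(\ma0)\ge1$ and $L^{-n}\le Q^{-20E}$, this shows that
\begin{equation}\label{decay}
S_{\uu,q}\ll q^{-20E},\qquad I(\ga)\ll(1+|\ga|)^{-20E},
\end{equation}
for $q\le Q$ and $|\ga|\le Q$. In particular $A(q)\ll q^{r-20E}\le q^{-3}$.

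It remains to show that $\mathfrak I\gg1$. We use a positive kernel, in the
manner of Schmidt \cite{schmidt4}. Let $1\le Y\le Q$. By \eqref{decay} we have
\begin{align*}
\mathfrak I
&=\int_{|\ga|\le Y}I(\ga)\prod_{l=1}^r\Big(1-\frac{|\gamma_l|}Y\Big)\dd\ga
+O(Y^{-1})\\
&=Y^r\int_{\R^m}\omega(\bxi)\prod_{l=1}^r
\Big(\frac{\sin\pi Yf_l(\bxi)}{\pi Yf_l(\bxi)}\Big)^2\dd\bxi+O(Y^{-1}).
\end{align*}
Let $\Sigma$ be the set of points on the Euclidean unit sphere in $\R^m$ at
which $|\ma f|\le1/(2Y)$. The map $\ma f$ is odd. By the Borsuk--Ulam theorem
it therefore vanishes somewhere on the unit sphere of each subspace of
dimension $r+1$. Since its coefficients are $O(1)$, the set $\Sigma$ meets
each such sphere in a cap of radius $\gg Y^{-1}$, and so in measure
$\gg Y^{-r}$. Averaging over rotations, we find that $\Sigma$ itself has
measure $\gg Y^{-r}$.

The last integrand is non-negative, and it is $\gg1$ at the points $t\bxi$
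with $\bxi\in\Sigma$ and $0\le t\le\frac12$. Hence
$\mathfrak I\ge c+O(Y^{-1})$, where $c>0$ depends only on $n$. Taking $Y$ to
be a sufficiently large constant completes the proof of
Proposition~\ref{p:major}.

\section{Trilinear forms modulo one}\label{s:inv}

We now prove Theorem~\ref{t:inv}. This section uses only Lemmas \ref{l:geom}
and \ref{l:vino}, and its constants depend only on $m$. We may assume that $L$
is large, since otherwise $s=0$ will do. Put
$$
k=18m^4,\qquad D=k!,\qquad\tau=\delta^{1/k}.
$$
The pairs with $\x=\ma0$ show that $\delta\ge(3L)^{-m}$, whence
\begin{equation}\label{tau}
\tau^{12}\gg L^{-1}.
\end{equation}
For $\x,\y\in\Z^m$ define
$$
d(\x,\y)=L^3\max_ia_i\|\Theta(\x,\y,\e_i)\|.
$$
This function is symmetric, and it is even and subadditive in each variable.
For $\z\in\Z^m$ we have
\begin{equation}\label{dz}
\|\Theta(\x,\y,\z)\|\le mL^{-3}d(\x,\y)|\z|_*.
\end{equation}
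The part of the kernel of the matrix $\Theta(\x,\cdot,\cdot)$ will be played
by the sets
$$
\B(\x;\lambda)=\{\y\in\Z^m:|\y|_*\le\lambda,\ d(\x,\y)\le\lambda\}.
$$
We write $\nu(\x)=\#\B(\x;1)/\#\A$, so that $\delta$ is the mean value of
$\nu$ on $\A$.

\begin{lemma}\label{l:bohr}
For any $\lambda>0$ and $\x,\x'\in\Z^m$ we have
$$
\#\B(\x;\lambda)\asymp_\lambda\nu(\x)\#\A,\qquad
\#\big(\B(\x;\lambda)\cap\B(\x';\lambda)\big)\gg_\lambda\nu(\x)\nu(\x')\#\A.
$$
Furthermore $\nu(\x-\x')\gg\nu(\x)\nu(\x')$.
\end{lemma}

\begin{proof}
Attach to $\y\in\B(\x;\lambda)$ the point of $[-\lambda,\lambda]^{2m}$ with
coordinates $y_i/a_i$ and $L^3a_i\vartheta_i$, where
$\vartheta_i\in[-\frac12,\frac12)$ is congruent to $\Theta(\x,\y,\e_i)$. If
two such points lie in a cube of side $\lambda'$, the corresponding vectors
differ by an element of $\B(\x;\lambda')$. Thus
$\#\B(\x;\lambda)\ll_{\lambda,\lambda'}\#\B(\x;\lambda')$, which gives the
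first claim.

The difference $\y-\y'$ takes $O_\lambda(\#\A)$ values on
$\B(\x;\lambda/2)\times\B(\x';\lambda/2)$. Some value is therefore taken
$\gg_\lambda\nu(\x)\nu(\x')\#\A$ times. If $\y_1-\y_1'=\y_2-\y_2'$ then
$\y_1-\y_2$ lies in $\B(\x;\lambda)\cap\B(\x';\lambda)$, and the second claim
follows. When $\lambda=\frac12$ this intersection is contained in
$\B(\x-\x';1)$, which gives the third.
\end{proof}

Next we find a point $\x_0$ at which $\nu$ is not too small, and is close to a
local minimum. The first paragraph of the proof adapts an argument of Lampert
\cite{lampert}, who credits the underlying idea to Moshkovitz and Zhu
\cite{mz}.

\begin{lemma}\label{l:base}
There exist $\x_0,\y_0\in\Z^m$ with $\nu(\x_0)\gg\delta^2$ and
$\nu(\y_0)\gg\delta$, such that
$$
\nu(\x_0+t\x)\gg\tau^2\nu(\x_0)
$$
for all $\x\in\B(\y_0;1/(2k^2))$ and all integers $1\le t\le k$.
\end{lemma}

\begin{proof}
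By Lemma~\ref{l:bohr} there is a constant $c>0$ such that
$\#\B(\y;\frac12)\ge8c\,\#\B(\y;1)$ for every $\y$. Let $\mathcal E$ be the
set of $\x\in\A$ with $\nu(\x)<c\delta$. The symmetry of $d$ gives
$$
\sum_{\y\in\A}\Big(\#\B(\y;1)-\frac{\#(\mathcal E\cap\B(\y;1))}{2c}\Big)
\ge\frac\delta2(\#\A)^2.
$$
Choose $\y_0$ for which the summand is at least $\frac\delta2\#\A$. Then
$\nu(\y_0)\ge\delta/2$, and $\B(\y_0;1)$ contains at most
$\frac14\#\B(\y_0;\frac12)$ points of $\mathcal E$. Given
$\x\in\B(\y_0;\frac12)$, we can therefore find $\uu\in\B(\y_0;\frac12)$ such
that neither $\uu$ nor $\x+\uu$ lies in $\mathcal E$. By Lemma~\ref{l:bohr} it
follows that $\nu(\x)\gg\delta^2$.

For $0\le j\le k$ let $\nu_j$ be the minimum of $\nu$ on $\B(\y_0;j/(2k))$.
Then $1=\nu_0\ge\cdots\ge\nu_k\gg\delta^2$, and so $\nu_{j+1}\gg\tau^2\nu_j$
for some $j<k$. Let $\x_0$ be a point at which $\nu_j$ is attained. The points
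$\x_0+t\x$ in the lemma lie in $\B(\y_0;(j+1)/(2k))$, and the result follows.
\end{proof}

Over a large field, if a symmetric matrix has maximal rank in a pencil, then
its kernel is isotropic for every member of the pencil. This principle goes
back to Flanders \cite{flanders}. The next lemma is our substitute for it. Its
strength lies in the fact that the loss is a power of $\tau$ rather than of
$\delta$.

\begin{lemma}\label{l:key}
There is a constant $c_1$ with the following property. For each
$\x\in\B(\y_0;1/(2k^2))$, the set $\mathcal Y(\x)$ of $\w\in\B(\x_0;c_1)$ such
that
$$
\|D\,\Theta(\x,\w,\z)\|\le c_1L^{-3}\max\{|\z|_*,d(\x_0,\z)\}
\quad\text{for all $\z\in\Z^m$}
$$
satisfies $\#\mathcal Y(\x)\gg\tau^6\nu(\x_0)\#\A$.
\end{lemma}

\begin{proof}
Call a linear form $\ell$ \emph{small} if $\|\ell(\e_i)\|\ll L^{-3}/a_i$ for
each $i$. Consider the tuples $(\y_1,\ldots,\y_k)$ with
$\y_t\in\B(\x_0+t\x;1)$, and put
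$$
\z_j=\sum_{t=1}^k(D/t)^j\y_t,\quad(0\le j\le k).
$$
These are integer vectors with $|\z_j|_*\ll1$. By Vandermonde's determinant,
the tuple is determined by $\z_0,\ldots,\z_{k-1}$. For $0\le j<k$ the linear
form
\begin{equation}\label{chain}
\Theta(\x_0,\z_{j+1},\cdot)+D\,\Theta(\x,\z_j,\cdot)
=\sum_{t=1}^k(D/t)^{j+1}\Theta(\x_0+t\x,\y_t,\cdot)
\end{equation}
is small.

Let $1\le j\le k-1$, and suppose that two tuples have the same value of
$\z_{j-1}$. Let $\w$ and $\w'$ be the differences between their values of
$\z_j$ and $\z_{j+1}$, respectively. On using \eqref{chain} for $j-1$ and for
$j$, we see that both
$$
\Theta(\x_0,\w,\cdot)\quad\text{and}\quad
\Theta(\x_0,\w',\cdot)+D\,\Theta(\x,\w,\cdot)
$$
are small. The first fact says that $d(\x_0,\w)\ll1$. The second, together
with \eqref{dz} and the symmetry of $\Theta$, gives
$$
\|D\,\Theta(\x,\w,\z)\|\ll L^{-3}|\z|_*+\|\Theta(\x_0,\z,\w')\|
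\ll L^{-3}\big(|\z|_*+d(\x_0,\z)\big).
$$
Thus $\w\in\mathcal Y(\x)$, provided that $c_1$ is large enough.

It follows that, once $\z_{j-1}$ is given, there are at most
$\#\mathcal Y(\x)$ possibilities for $\z_j$. There are $O(\#\A)$ possibilities
for $\z_0$. Counting the tuples by means of Lemma~\ref{l:base}, we obtain
$$
\big(\tau^2\nu(\x_0)\#\A\big)^k\ll\#\A\cdot\big(\#\mathcal Y(\x)\big)^{k-1}.
$$
Finally $\tau^2\nu(\x_0)\gg\tau^{2k+2}\ge\tau^{4(k-1)}$, and the lemma
follows.
\end{proof}

We now need coordinates. Let
$$
\phi(\y)=2k^2\max\{|\y|_*,\ d(\x_0,\y),\ d(\y_0,\y)\}.
$$

\begin{lemma}\label{l:box}
There are linearly independent $\vv_1,\ldots,\vv_s\in\Z^m$ and numbers
$b_i\ge1$ such that $\phi(\vv_i)\le1/b_i$ and
$b_1\cdots b_s\gg\delta^6\#\A$.
\end{lemma}

\begin{proof}
Define a norm on $\R^{3m}$ by letting $\psi(\y,\uu,\uu')$ be $2k^2$ times the
largest of the numbers
$$
|\y|_*,\qquad L^3a_i|\Theta(\x_0,\y,\e_i)-u_i|,\qquad
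L^3a_i|\Theta(\y_0,\y,\e_i)-u_i'|.
$$
Then $\phi(\y)$ is the minimum of $\psi(\y,\uu,\uu')$ over
$\uu,\uu'\in\Z^m$. A non-zero vector of $\Z^{3m}$ has $\psi\ge L^{-1}$, and it
has $\psi\ge L^3$ if $\y=\ma0$. By Lemmas \ref{l:bohr} and \ref{l:base}, the
number of integer vectors with $\psi\le1$ is $\gg\delta^3\#\A$.

Let $1/b_1,\ldots,1/b_\rho$ be those successive minima of $\Z^{3m}$ which do
not exceed $1$. Thus $1\le b_i\le L$, and
$b_1\cdots b_\rho\gg\delta^3\#\A$ by Lemma~\ref{l:geom}(a). Choose independent
vectors attaining these minima. Let $\vv_1,\ldots,\vv_\rho$ be their
$\y$-components, which span a subspace $X\subseteq\R^m$ of dimension $s$, say.

The sums $\sum_in_i\vv_i$ with integers $0\le n_i\le Lb_i$ are distinct.
Indeed, a coincidence would produce a non-zero vector of $\Z^{3m}$ with
$\y=\ma0$ and $\psi\le3mL<L^3$. These sums lie in $X$ and have
$|\cdot|_*\le3mL$. By Lemma~\ref{l:geom}(a), the lattice $X\cap\Z^m$ has
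$O(L^s\#\A)$ such points. Hence $L^\rho b_1\cdots b_\rho\ll L^s\#\A$, and so
$L^{\rho-s}\ll\delta^{-3}$. We keep $s$ of the $\vv_i$ which are linearly
independent. This reduces the product of the $b_i$ by a factor of at most
$L^{\rho-s}$.
\end{proof}

We can now finish the proof of Theorem~\ref{t:inv}. Take the $\vv_i$ from
Lemma~\ref{l:box}, and discard those with $b_i<c_2\tau^{-6}$, for a large
constant $c_2$. Fix three of the remaining indices $i,j,l$, not necessarily
distinct, and put $\theta=D\,\Theta(\vv_i,\vv_j,\vv_l)$.

Let $g\in[1,b_i]$ be an integer. Then $\phi(g\vv_i)\le1$, so that
Lemma~\ref{l:key} applies to $\x=g\vv_i$. If $\w\in\mathcal Y(\x)$ and
$t\in[1,b_j]$ is an integer, then $\w-t\vv_j$ lies in $\B(\x_0;c_1+1)$, a set
with $O(\nu(\x_0)\#\A)$ elements. Some element therefore arises from
$\gg\tau^6b_j$ values of $t$. We subtract the least of these values from the
others. Since $c_2$ is large, this produces $\gg\tau^6b_j$ integers
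$t\in[1,b_j]$ with $t\vv_j\in\mathcal Y(\x)-\mathcal Y(\x)$. Taking
$\z=\vv_l$ in the definition of $\mathcal Y(\x)$, we find that each of them
satisfies
$$
\|gt\theta\|\ll L^{-3}/b_l.
$$

By \eqref{tau} we may apply Lemma~\ref{l:vino}. It provides a positive integer
$q\ll\tau^{-6}$, depending on $g$, such that
$$
\|gq\theta\|\ll\tau^{-6}L^{-3}/(b_jb_l).
$$
One value of $q$ occurs for $\gg\tau^6b_i$ integers $g$. A second application
of Lemma~\ref{l:vino}, again justified by \eqref{tau}, provides a positive
integer $q'\ll\tau^{-6}$ such that
$$
\|qq'\theta\|\ll\tau^{-12}L^{-3}/(b_ib_jb_l).
$$

Let $M$ be $D$ times the product of the integers $qq'$ over all triples
$(i,j,l)$. Then $M\ll\tau^{-12m^3}$ and
$$
\|\Theta(M\vv_i,M\vv_j,M\vv_l)\|\ll M^3\tau^{-12}L^{-3}/(b_ib_jb_l).
$$
Replace $\vv_i$ by $M\vv_i$ and $b_i$ by $c_3\tau^4b_i/M$, for a small
constant $c_3>0$, and discard any index whose new $b_i$ is less than $1$. The
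displayed inequalities in the conclusion of Theorem~\ref{t:inv} now hold. Each
index from Lemma~\ref{l:box}, whether discarded or not, has reduced the
product of the $b_i$ by a factor $O(\tau^{-18m^3})$. The total loss is
$O(\tau^{-k})=O(\delta^{-1})$, and the theorem is proved.

\section{The truncated singular series}\label{s:ss}

It remains to prove Proposition~\ref{p:ss}. The function $A(q)$ is
multiplicative, and
$$
\sigma(p^k):=\sum_{i=0}^kA(p^i)
=p^{k(r-m)}\#\{\x\bmod p^k:\ma F(\x)\equiv\ma0\bmod p^k\}.
$$
Let $Y$ be a positive integer with $Y!\le Q$. The bound for $A(q)$ in
Proposition~\ref{p:major} gives
\begin{equation}\label{euler}
\mathfrak S(Q)=\sum_{q\mid Y!}A(q)+O(Y^{-1})
=\prod_{p^k\|Y!}\sigma(p^k)+O(Y^{-1}).
\end{equation}
It also shows that each factor here is $1+O(p^{-3})$. Hence there is a
constant $p_0$, depending only on $n$, such that the factors with $p>p_0$ have
product at least $\frac12$. We will show that
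\begin{equation}\label{local}
\sigma(p^k)\gg1\quad\text{for all $p\le p_0$ and $k\ge1$.}
\end{equation}
Proposition~\ref{p:ss} then follows on taking $Y$ to be a large constant in
\eqref{euler}.

Fix $p\le p_0$. As in the work of Dietmann and Wooley \cite{dw}, we pass to a
system with high rank modulo $p$ and compare the number of its zeros with the
number of its degenerate points. The \emph{slice rank} of a trilinear form $G$
on $\F_p^m$ is the least number of terms needed to write it as a sum of
products, each consisting of a linear form in one argument and a bilinear form
in the other two. Its \emph{analytic rank} is the number $a$ such that
$G(\x,\y,\cdot)$ vanishes for a proportion $p^{-a}$ of all pairs $(\x,\y)$.
Lampert \cite[Theorem 1.2]{lampert} has shown that, for every $p$, the slice
rank is at most
\begin{equation}\label{lamp}
5a+4\log_p(a+1)+29.
\end{equation}

\begin{lemma}\label{l:min}
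There are lattices $\Lambda\subseteq\Z^m$ and $\Gamma\subseteq\Z^r$, whose
indices are powers of $p$ of size $O(1)$, such that
$\ma F(\Lambda,\Lambda,\Lambda)\subseteq\Gamma$ and the following holds. Let
$\ma G:(\Z^m)^3\to\Z^r$ be the map $\ma F$ written in bases of $\Lambda$ and
$\Gamma$. Then $\la.\ma G$ has analytic rank greater than $110r$ modulo $p$,
for every $\la\in\Z^r\setminus p\Z^r$.
\end{lemma}

\begin{proof}
Say that a pair $(\Lambda,\Gamma)$ has \emph{level} $j$ if
$\ma F(\Lambda,\Lambda,\Lambda)\subseteq\Gamma$, the index of $\Gamma$ is
$p^j$, and the index of $\Lambda$ is a power of $p$ not exceeding
$p^{(K-1)j}$. Thus $(\Z^m,\Z^r)$ has level $0$.

Suppose that a pair has level $j$, with $p^j\le L$. Let $\vv_1,\ldots,\vv_m$
be independent vectors attaining the successive minima of $\Lambda$ for
$|\cdot|_*$, and put $b_i=1/|\vv_i|_*$. Give $\Gamma$ the norm
$\max_l|g_l|/t_l$. Since $p^j\Z^r\subseteq\Gamma$, its minima $\mu_l$ are at
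most $L$. Lemma~\ref{l:geom}(b) therefore gives
$$
\prod_ib_i\gg p^{-(K-1)j}\prod_ia_i,\qquad
\prod_l\max\{1,L^2/\mu_l\}\ll p^{-j}\prod_l(L^2t_l).
$$
In view of \eqref{Fbound} we may apply Proposition~\ref{p:comp} to the
restriction of $\ma F$, and it yields $p^j\ll1$. As $L$ is large, there is
thus an integer $j\ll1$ such that some pair $(\Lambda,\Gamma)$ has level $j$
and no pair has level $j+1$.

For this pair, $\la.\ma G$ has slice rank greater than $K-1$ modulo $p$. For
otherwise it vanishes on $X\times X\times X$, for a subspace
$X\subseteq\F_p^m$ of codimension at most $K-1$. The inverse image of $X$ in
$\Lambda$, together with the kernel of $\la$ modulo $p$ in $\Gamma$, would
then be a pair of level $j+1$. Finally $K-1\ge619r$, whereas \eqref{lamp} is
at most $611r$ when $a\le110r$.
\end{proof}

Let $\kappa=1$ if $p\le3$ and $\kappa=0$ if $p\ge5$. We give $\Z_p^m$ its
Haar probability measure.

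\begin{lemma}\label{l:point}
There exists $\x_0\in\Z_p^m$ such that
$\ma G(\x_0)\equiv\ma0\bmod p^{2\kappa+1}$ and the image of the Jacobian map
$3\ma G(\x_0,\x_0,\cdot)$ contains $p^\kappa\Z_p^r$.
\end{lemma}

\begin{proof}
We first show that the congruence holds on a set of measure at least
$p^{-50r}$. If $p\ge5$ then Warning's second theorem \cite{warning} gives the
lower bound $p^{-3r}$. If $p\le3$ we use a familiar device with binomial
coefficients (compare \cite{wilson}). By Lucas' theorem,
$$
g(\x)=\prod_{l=1}^r\binom{G_l(\x)-1}{p^3-1}\bmod p
$$
is a function on $(\Z/p^3\Z)^m$ which is non-zero precisely when
$\ma G(\x)\equiv\ma0\bmod p^3$. In particular $g(\ma0)\ne0$. It is annihilated
by any $d+1$ difference operators, where $d=3r(p^3-1)$. Any non-zero function
with this property has support of density at least $2^{-d}$. This follows by
induction on $d$, because a non-constant function has a non-zero difference,
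and taking a difference at most doubles the size of the support. It remains to
note that $2^{-d}\ge p^{-50r}$ for $p=2,3$.

Now let $\varpi=4$ if $p=2$, and $\varpi=p$ otherwise. Call $\x$
\emph{degenerate} if $\la.\ma G(\x,\x,\cdot)\equiv0\bmod\varpi$ for some
$\la\in\Z^r\setminus p\Z^r$. For a given $\la$, the measure of such $\x$ is
the mean value of $e(\la.\ma G(\x,\x,\z)/\varpi)$ over $\x$ and $\z$. By
Cauchy's inequality and one differencing in $\x$, the square of this mean is
at most the proportion of pairs $(\y,\z)$ with
$2\la.\ma G(\cdot,\y,\z)\equiv0\bmod\varpi$. That proportion is less than
$p^{-110r}$, by Lemma~\ref{l:min}. The degenerate points therefore have
measure at most $\varpi^rp^{-55r}\le p^{-53r}$.

Hence the congruence has a solution $\x_0$ which is not degenerate. The $r$
elementary divisors of $\ma G(\x_0,\x_0,\cdot)$ then all divide $\varpi/p$,
and the lemma follows.
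\end{proof}

We conclude with Hensel's argument. By Lemma~\ref{l:point} there is an
$m\times r$ matrix $B$ over $\Z_p$ with
$3\ma G(\x_0,\x_0,B\uu)=p^\kappa\uu$ for all $\uu$. For each
$\x\equiv\x_0\bmod p^{2\kappa+1}$, the polynomial map
$$
\uu\mapsto p^{-2\kappa-1}\ma G(\x+p^{\kappa+1}B\uu)
$$
has coefficients in $\Z_p$ and reduces to a translation modulo $p$. It is
therefore a bijection modulo $p^k$, and so vanishes modulo $p^k$ on a set of
$\uu$ of measure $p^{-kr}$. Integrating over $\x$ and $\uu$, we see that
$\ma G\equiv\ma0\bmod p^k$ on a subset of $\Z_p^m$ of measure at least
$p^{-3m-kr}$. In the original coordinates this gives
$$
\sigma(p^k)\ge p^{-3m}[\Z^m:\Lambda]^{-1}\gg1.
$$
This is \eqref{local}, and the proof of Proposition~\ref{p:ss} is complete.

\end{document}
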